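# Corrections to scaling in critical planar percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study critical site percolation on the triangular lattice beyond leading order. The Laplace transform of the cluster size is shown to have a two-term expansion with the correction exponent $72/91$ predicted by Aharony–Asikainen and by Ziff. Connection probabilities have a corresponding expansion, with a correction of relative order $n^{-3/2}$ and a remainder of relative order $n^{-2+\varepsilon}$. For two points the correction vanishes. The proof deforms the lattice continuously into a coarser copy of itself and controls the deformation by a Liouville theorem for the scaling limit.

## 1 Introduction

Smirnov's theorem [S] made it possible to compute the leading exponents of critical site percolation on the triangular lattice [LSW, SW]. These computations determine probabilities up to factors $n^{o(1)}$. Schramm [Sch] asked for sharper estimates, and for the speed at which the lattice approaches its limit. Polynomial rates were found in [MNW, BCL2, BR]. Building on the last of these, Du, Gao, Li and Zhuang [DGLZ] obtained asymptotics $Cn^{-\alpha}(1+O(n^{-c}))$ for half-plane arm events and for certain polychromatic ones. Their exponent $c$ is not explicit. They also leave open the planar one-arm event, which governs the size of clusters.

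The true size of the corrections is an old question. For the cluster $\mathcal C$ of the origin one expects
$$\mathbb P[|\mathcal C|\ge s]= a\,s^{-5/91}(1+b\,s^{-\Omega}+\cdots),$$
and the *correction-to-scaling exponent* $\Omega$ has been measured since 1976. The values $55/91$, $64/91$ and $96/91$ have all been proposed; see [Z] for the history. Aharony and Asikainen [AA], and Ziff [Z], predicted $\Omega=72/91$, which corresponds to $n^{-3/2}$ at length scale $n$. The next correction is expected at order $n^{-2}$, from Nienhuis' leading irrelevant exponent [N].

Ziff's argument uses Cardy's annulus formula, since proved in [SXZ]. That formula concerns the scaling limit. To reach the same order on the lattice, one must show that all other discretization effects are smaller than $n^{-3/2}$, far below the known rates. This is done here.

### 1.1 Main results

Color the sites of $\mathbb T=\mathbb Z+e^{i\pi/3}\mathbb Z$ red or blue by independent fair coins. Clusters and connections $\leftrightarrow$ refer to red sites. Let $M(h)=\mathbb E[1-e^{-h|\mathcal C|}]$.

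**Theorem 1.1.** *There are $A>0$ and $B\in\mathbb R$ such that, for every $\varepsilon>0$, as $h\downarrow0$,*
$$M(h)=Ah^{5/91}\Big(1+Bh^{72/91}+O\big(h^{81/91-\varepsilon}\big)\Big).$$

For a tuple $z=(z_1,\dots,z_k)$ of distinct points, let $\rho(z)=\min_{i\ne j}|z_i-z_j|$. Call $F$ *homogeneous of degree $-a$* if $F(wz)=|w|^{-a}F(z)$ for all $w\in\mathbb C^*$.

**Theorem 1.2.** *For each $k\ge2$ there are continuous functions $F_k>0$ and $G_k$, homogeneous of degrees $-5k/48$ and $-5k/48-3/2$, such that for every $\varepsilon>0$,*
$$\mathbb P[z_1\leftrightarrow\cdots\leftrightarrow z_k]=F_k(z)+G_k(z)+O\big(\rho(z)^{-5k/48-2+\varepsilon}\big).\tag{1.1}$$
*Moreover $G_2=0$, so that $\mathbb P[0\leftrightarrow z]=c|z|^{-5/24}\big(1+O(|z|^{-2+\varepsilon})\big)$.*

Let $\pi(n)$ be the one-arm probability. Since $\mathbb P[0\leftrightarrow n]/\pi(n)^2$ has a positive limit [Cam], the leading term already gives $\pi(n)\sim c'n^{-5/48}$, the case left open in [DGLZ].

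The exponent $3/2$ cannot be improved for local observables in general.

**Theorem 1.3.** *There are $k$ and $a$ with the following property. Conditionally on all sites within distance $a$ of $z_1$ being red, the connection probability has an expansion of the form (1.1) whose second term is not identically zero.*

The remainder in (1.1) comes from the next estimate. Its exponent $4$ is the one predicted in [N]. The four-arm bound would give only $5/4$.

**Theorem 1.4.** *Let $\varphi$ be a function of finitely many colors which has mean zero and is invariant under rotation by $\pi/3$ and under exchange of the colors. Then $|\mathbb E[\varphi\mathbf 1_E]|\le C(\varphi,\varepsilon)R^{-4+\varepsilon}$ for the crossing event $E$ of any lattice quadrilateral containing the disk of radius $R$ about $0$.*

### 1.2 Comments

As in [DGLZ], exact powers will come from comparing two mesh sizes. We make the comparison by interpolation. The plane is cut into large cells, and each cell carries the coarse lattice with probability $t$. Interpolations between lattices, and lattices glued from large triangular pieces, were considered by Beffara [B1, B2]. There are three difficulties.

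The first is that the mixed lattices are not triangular. We show that for large cells they are close to the triangular lattice at all large scales. The tool is an orthogonality identity from OpenAI's proof of Cardy's formula for Voronoi percolation [O].

The second is that the derivative in $t$ is a sum over about $n^2$ cells, so each term must be very small. We prove Theorem 1.4 for the mixed lattices by a blow-up argument of the kind used in elliptic regularity and homogenization [AL]. A slowly decaying perturbation would produce a continuum field with a forbidden exponent. No rate of convergence is needed as input.

The third is that an observable such as "this site belongs to the cluster" changes during the deformation. Up to negligible terms it moves in a two-dimensional space. The whole deformation acts on this space by a matrix, whose two eigenvalues produce the two terms of each expansion.

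**Remark 1.5.** 1) We do not prove that $B\ne0$, although simulations indicate this [Z]. Theorem 1.1 excludes every correction to $M$ larger than $h^{72/91}$, in particular the exponents $55/91$ and $64/91$. It gives $72/91$ as the exact exponent unless this one amplitude vanishes.

2) Theorem 1.1 concerns the Laplace transform. It yields the leading term of $\mathbb P[|\mathcal C|\ge s]$, but not the second.

Section 2 sets up the mixed lattices and local insertions. Section 3 states the Liouville theorem and derives lattice estimates from it. Section 4 proves the main theorems, and Section 5 proves the Liouville theorem. The scaling limit of the mixed lattices is treated in Appendix A.

## 2 Notation and preparatory results

### 2.1 Notation and conventions

Sites are identified with hexagons, and $B_r$ is the open disk of radius $r$ about $0$. For a signed measure, $|\cdot|$ is the total variation. Put
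$$x_0=\tfrac5{48},\qquad x_1=x_0+\tfrac32=\tfrac{77}{48},\qquad x_2=x_0+2=\tfrac{101}{48}.$$
The number $\varepsilon>0$ is small and may be multiplied by a constant from line to line. Constants may depend on it.

### 2.2 Setting for percolation

Let $\zeta_m=m+1+me^{i\pi/3}$. The graph balls of radius $m$ centered on $\zeta_m\mathbb T$ partition $\mathbb T$, and their adjacency graph is the triangular lattice $\zeta_m\mathbb T$. The same holds for $\bar\zeta_m$. Fix $\zeta\in\{\zeta_1,\bar\zeta_1,\zeta_2,\bar\zeta_2\}$, let $\lambda=|\zeta|\in\{\sqrt7,\sqrt{19}\}$, and call the corresponding balls **flowers**.

Group the flowers in the same way into balls of radius $L$, called **cells**, centered on $\Lambda=\zeta\zeta_L\mathbb T$. Both partitions are invariant under rotation by $\pi/3$ about any point of $\Lambda$. Let $D_r(x)$ be the union of the cells within graph distance $r$ of $x$ in $\Lambda$, and let $D_r=D_r(0)$. Until the end of Section 4.1 the unit of length is the spacing of $\Lambda$. Thus $B_{0.8r}\subset D_r\subset B_{r+1}$ for large $r$.

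An **environment** declares some cells *tied*. Its **tiles** are the flowers of the tied cells and the hexagons of the others. Tiles are colored by independent fair coins.

Under $\mathbb P_{\mathbf t}$, cell $x$ is tied with probability $t_x$, independently of the others. The colorings of the cells are then independent, with laws $(1-t_x)\nu_0+t_x\nu_1$, where $\nu_0$ is the untied law and $\nu_1$ the tied one. The case $\mathbf t=0$ is the original model, which we call the **pure lattice**. The case $\mathbf t=1$ is its image under $z\mapsto\zeta z$.

A sequence of environments, rescaled so that the hexagons have size $\delta_n\to0$, is **regular** if each bounded set contains $o(\delta_n^{-2})$ vertices at which tiles of both kinds meet. This is automatic when $L=L_n\to\infty$.

### 2.3 Some classical tools

Besides the Harris, BK and RSW inequalities, we use the following facts about the pure lattice.

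- **(T1)** $\pi(n)=n^{-x_0+o(1)}$ [LSW]. The probability that $k$ sites at mutual distances of order $n$ are connected is of order $\pi(n)^k$, by RSW gluing.
- **(T2)** The limiting probability of a red crossing of an annulus with ratio of radii $q$ is $\Pi(q)=\sqrt{3/2}\,\big(q^{x_0}-q^{x_1}+O(q^{x_2})\big)$ as $q\to0$. This is the expansion of the exact formula in [SXZ].
- **(T3)** Fix $\delta>0$ and restrict the configuration to a square of side $n$. With probability tending to $1$ as $\eta\to0$, uniformly in large $n$, every cluster of diameter at least $\delta n$ has at least $\eta n^2\pi(n)$ sites [CCK].
- **(T4)** The number of sites of $B_{2n}$ connected to distance $n/2$, divided by $n^2\pi(n)$, has all exponential moments bounded uniformly in $n$ [Ki].

### 2.4 States and the scaling limit

An **outer state** $o$ is a bounded simply connected domain $\Omega\ni0$ whose boundary is divided into finitely many arcs of alternating colors, or is monochromatic. Boundaries are understood as prime ends, and arcs may degenerate to points.

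An **inner state** $i$ is a continuum $K\ni0$ with connected complement, whose boundary is colored in the same way. In addition its red arcs are wired into the blocks of a non-crossing partition, and at most one block is *marked*.

Convergence of states means Carathéodory convergence of the marked domains, with the same wiring. States with a bounded number of arcs, lying between two fixed disks, form a compact set.

If $K\subset\Omega$, a coloring of $\Omega\setminus K$ determines an **outcome**. This is the partition of the red arcs of $o$ by red connectivity, together with the block, if any, joined to the marked block.

**Proposition 2.1.** *There is $L_0$ such that RSW holds uniformly over all environments with $L\ge L_0$. There is also a continuous family of laws $p(i,o)$ on outcomes with the following properties.*

1. *Along any regular sequence with $L\ge L_0$, if lattice states $(i_n,o_n)$ converge to $(i,o)$, the law of the outcome converges to $p(i,o)$.*
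2. *If $\psi$ is conformal on $\Omega$ and fixes $0$, then $p(\psi i,\psi o)=p(i,o)$.*

The proof is in Appendix A. We always take $L\ge L_0$, and write $p(\mu,o)=\int p(i,o)\,\mu(di)$.

### 2.5 Insertions and their limits

An **insertion** $O$ of radius $r$ is a signed measure on colorings of $D_r$ carrying at most one marked site. It is used in place of the law of the colors in $D_r$. Insertions of different radii are added after extending them by that law.

Let $R\ge r$. Each coloring of the hexagons surrounding $D_R$ makes $D_R$ an outer state, and $O$ and $\mathbb P_{\mathbf t}$ induce a signed measure on its outcomes. Let $N_O(R)$ be the largest total variation of this measure.

Suppose that insertions $O_j$ are placed in disks $D_{r_j}(y_j)$ which neither overlap nor touch. Let $f$ be determined by their outcomes and the colors outside, with $|f|\le1$. Conditioning on those colors gives
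$$\Big|\int f\Big|\le\prod_jN_{O_j}(r_j).\tag{2.1}$$
The same product therefore bounds $N$ for the combined insertion in any disk containing all the $D_{r_j}(y_j)$. In particular $N_O$ is non-increasing.

We distinguish the following classes.

- An insertion is **neutral** if it carries no mark and has total mass zero.
- It is **magnetic** if its marginal on colorings vanishes.
- It is **symmetric** if it is invariant under rotation by $\pi/3$ and, in the neutral case, under exchange of the colors. For symmetric insertions, $\mathbf t$ is always assumed rotation invariant too.

The derivative of $\mathbb P_{\mathbf t}$ in $t_x$ is the symmetric neutral insertion $\Xi_x=\nu_1-\nu_0$. The basic magnetic insertion is
$$\sigma=(\text{ordinary law, with a mark at }0)-(\text{ordinary law, with no mark}).$$
For magnetic $O_j$, let $\langle\prod_jO_j(z_j)\rangle$ be the mass of the event that all marks are present and lie in one cluster. Thus $\langle\prod_j\sigma(z_j)\rangle=\mathbb P[z_1\leftrightarrow\cdots\leftrightarrow z_k]$. Let $A_R(O)$ be the mass of the event that the mark is connected to $\partial B_R$.

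Now consider insertions $O_n$ under laws $\mathbb P_{\mathbf t_n}$. Divide lengths by $r_n\to\infty$, and assume that the possible environments are then regular. Write $N_n(r)=N_{O_n}(rr_n)$, and let $u_n(o_n)$ be the signed measure on the outcomes of a lattice outer state $o_n$. Let $\mathcal O_k(r)$ be the compact set of outer states with at most $k$ arcs and $B_{r/3}\subset\Omega\subset B_{2r}$. For a function $u$ on outer states put
$$\|u\|_r=\sup\{|u(o)|:\Omega\supset\bar B_r\}.$$

**Lemma 2.2.** *Suppose $N_n(s)\le1$. Along a subsequence there is a signed measure $\mu$ on inner states in $B_{3s}$ such that:*

1. *$u_n(o_n)\to p(\mu,o)$ whenever $o_n\to o$ and $\Omega\supset\bar B_{3s}$. This remains true after any regular change of the environment outside $B_{3s}$.*
2. *For $r\ge10s$, with universal constants $\eta_k\to0$,*
$$\|p(\mu,\cdot)\|_r\le\liminf N_n(r)\le\limsup N_n(r)\le\sup_{o\in\mathcal O_k(r)}|p(\mu,o)|+\eta_k.$$
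3. *After dilation by $1/s$, $\mu$ lies in a fixed tight family of total variation at most $1$.*

*The same holds if $O_n$ is a signed combination of lattice inner states.*

*Proof.* The coloring of the ring of cells around $D_{sr_n}$ and the outcome inside it together form an inner state. So $O_n$ may be replaced by a signed combination of inner states of total variation at most $1$.

Starting from such a state, reveal every interface issuing from its boundary until it returns or leaves $D_{2sr_n}$. Reveal also everything these interfaces cut off from infinity. The result is an inner state with at most as many arcs as there are interfaces crossing the annulus. By RSW and BK, this number has a geometric tail uniformly in the environment. The resulting signed measures, averaged over the environment, are therefore tight. Let $\mu$ be a weak limit. This gives 3, and Proposition 2.1 gives 1.

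The lower bound in 2 follows from 1 and (2.1). For the upper bound, fix the boundary colors of $D_{rr_n}$. Reveal the interfaces issuing from this boundary until they return or touch $D_{rr_n/2}$, and everything they cut off from $0$. What remains is an outer state $o_n$ whose outcome determines the original one. We have $|u_n(o_n)|\le1$, and $o_n\in\mathcal O_k(r)$ with probability at least $1-\eta_k$. By compactness, the convergence in 1 is uniform on $\mathcal O_k(r)$. ∎

A **field** is a function $u$ on outer states with the following property. For every $s>0$ there is a finite signed or complex measure $\mu_s$ on inner states in $B_s$ such that $u(o)=p(\mu_s,o)$ whenever $\Omega\supset\bar B_s$. Neutral, magnetic and symmetric fields are defined by the same conditions as for insertions, imposed on the measures $u(o)$.

A diagonal argument in Lemma 2.2 gives the following.

**Lemma 2.3.** *Suppose that $O_n$ has radius $o(r_n)$, that $N_n(1)=1$, and that $\limsup N_n(s)\le w(s)<\infty$ for every $s>0$. Then a subsequence of $u_n$ converges to a nonzero field $u$ of the same class, with $\|u\|_s\le w(s)$.*

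## 3 Decay of insertions

### 3.1 The Liouville theorem

Let $\mathcal S_b$ be the space of fields with $\|u\|_r=O(r^{-b})$ as $r\to0$. Dilations act on it. We call $x$ an **exponent** of $u$ if $u$ has a nonzero component in the generalized eigenspace belonging to $u(w\,\cdot)=w^{-x}u$, $w>0$.

**Proposition 3.1.** *The space $\mathcal S_b$ is finite-dimensional. Let $u\in\mathcal S_b$.*

1. *If $u$ is neutral, its exponents have real part at least $5/4$. If it is also symmetric, they have real part at least $4$.*
2. *If $u$ is magnetic, its exponents with real part below $x_2$ lie in $\{x_0,x_0+1,x_1\}$.*
3. *If $u$ is symmetric magnetic and $b<x_2$, then $u=u_0+u_1$, where $u_j(\psi o)=|\psi'(0)|^{-x_j}u_j(o)$ for all conformal $\psi$ fixing $0$. If $u_j$ vanishes on the unit disk with red boundary, then $u_j=0$.*

The proof is postponed to Section 5.

### 3.2 A three-circle inequality

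Call a compact interval $I=[b_1,b_2]$ **free** for a class if it lies in the corresponding set below.

| Class | Set |
|---|---|
| neutral | $[0,5/4)$ |
| symmetric neutral | $[0,4)$ |
| magnetic | $[0,x_2)\setminus\{x_0,x_0+1,x_1\}$ |
| symmetric magnetic | $[0,x_2)\setminus\{x_0,x_1\}$ |

In Propositions 3.2 and 3.3, $L$ is large in terms of the exponents involved, and the constants do not depend on $L$, $\mathbf t$ or the insertion. All radii are at least $1$ and at least the radius of the insertion.

**Proposition 3.2.** *Let $I$ be free for the class of $O$, and write $N=N_O$.*

1. *For $b\in I$ and $r\le s\le R$, we have $s^bN(s)\le C\max\{r^bN(r),R^bN(R)\}$.*
2. *Either $R^{b_1}N(R)\to\infty$, or $N(R)\le C(r/R)^{b_2}N(r)$ for all $r\le R$.*

*Proof.* Put $\phi_b(s)=s^bN(s)$. We claim that for some $K$,
$$\phi_b(s)\le\tfrac12\sup_{[s/K,Ks]}\phi_b\tag{3.1}$$
whenever $b\in I$ and $s/K$ is an admissible radius.

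Otherwise take counterexamples with $K_n,L_n\to\infty$ and $b_n\to b$. After normalization, Lemma 2.3 gives a nonzero field with $\|u\|_s\le2s^{-b}$ for all $s>0$. Then $w^bu(w\,\cdot)$ is bounded over $w\in(0,\infty)$, so every exponent of $u$ has real part $b$. This contradicts Proposition 3.1.

By (3.1), the supremum of $\phi_b$ on $[r,KR]$ equals its supremum on $[r,Kr]\cup[R,KR]$. Since $N$ is non-increasing, this proves 1.

If $\phi_{b_1}$ does not tend to infinity, it is bounded by part 1. Whenever $\phi_b$ is bounded, (3.1) gives $\sup_{[Kr,\infty)}\phi_b\le\frac12\sup_{[r,\infty)}\phi_b$. Hence $\phi_{b+c}\to0$ for some $c=c(K)>0$. After finitely many steps $\phi_{b_2}\to0$. Letting the outer radius in part 1 tend to infinity proves 2. ∎

The first alternative is impossible when $b_1=0$. Therefore
$$N_O(R)\le C(r/R)^bN_O(r),\qquad b=\begin{cases}6/5&\text{if $O$ is neutral,}\\4-\varepsilon&\text{if $O$ is symmetric neutral,}\\x_0-\varepsilon&\text{if $O$ is magnetic.}\end{cases}\tag{3.2}$$
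Taking $\mathbf t=0$ and $O=\varphi\,d\mathbb P$ proves **Theorem 1.4**.

### 3.3 The slow magnetic insertions

For $j=1,2$, define $O^j$ like $\sigma$, using the pure-lattice coloring of $D_4$ with all sites of $B_j$ turned red. Let $E_1=\mathbb RO^1$ and $E_2=\mathbb RO^1+\mathbb RO^2$. On these spaces $|O|$ denotes the norm of the coefficient vector. Put $\ell_R=A_{2R}$ when working with $E_1$, and $\ell_R=(A_{2R},A_{4R})$ when working with $E_2$. In the maximum norm, $|\ell_R(O)|\le N_O(R)$.

**Proposition 3.3.** *Let $d\in\{1,2\}$ and $x_{d-1}<b<x_d$. There is $R_1$ such that:*

1. *For $O\in E_d$, $R\ge R_1$ and $4\le s\le R$,*
$$|O|+s^bN_O(s)\le CR^b|\ell_R(O)|.\tag{3.3}$$
2. *There is a linear map $\mathsf P_d$ from symmetric magnetic insertions to $E_d$, measurable in $\mathbf t$, with the following property. If $Q$ has radius $r$, then $|\mathsf P_dQ|\le Cr^bN_Q(r)$, and*
$$N_{\mathsf P_dQ}(s)\le C(r/s)^bN_Q(r)\quad(s\le r),\qquad N_{Q-\mathsf P_dQ}(s)\le C(r/s)^bN_Q(r)\quad(s\ge r).\tag{3.4}$$

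*Proof.* For every $\eta>0$ there is $K$ such that symmetric magnetic insertions satisfy
$$\phi_b(R)\le\eta\sup_{[R/K,R]}\phi_b+KR^b|\ell_R(O)|.$$
Otherwise Lemma 2.3 gives a nonzero symmetric magnetic field in $\mathcal S_b$ which vanishes on $d$ red disks of different radii. Proposition 3.1(3) excludes this. Combining with Proposition 3.2(1) and taking $\eta$ small, we get
$$s^bN_O(s)\le C\big(r^bN_O(r)+R^b|\ell_R(O)|\big),\qquad r\le s\le R.\tag{3.5}$$

As $L\to\infty$, $A_R(O^j)\to\Pi(j/R)$ uniformly in $\mathbf t$, by Proposition 2.1. Both coefficients in (T2) are nonzero. Hence for large $R_1$, and then large $L$,
$$N_O(R_1)\ge|\ell_{R_1}(O)|\ge cR_1^{-x_{d-1}}|O|\qquad(O\in E_d),$$
with $c$ independent of $R_1$. Use this in (3.5) with $r=4$ and $s=R_1$. For large $R_1$ the first term on the right is absorbed, giving $|O|\le CR^b|\ell_R(O)|$. A second use of (3.5) proves (3.3).

In particular $\ell_R$ is a bijection from $E_d$ to $\mathbb R^d$. For part 2 we may assume $r\ge R_1$. Let $Q^R\in E_d$ solve $\ell_R(Q^R)=\ell_R(Q)$. Apply (3.3) at radius $s$ with an exponent $b'\in(x_{d-1},b)$, and then (3.5) to $Q-Q^R$. For $r\le s\le R$,
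$$N_{Q^R}(r)\le C(s/r)^{b'}N_{Q^R}(s)\le C(s/r)^{b'}N_Q(r)+C(s/r)^{b'-b}\big(N_Q(r)+N_{Q^R}(r)\big).$$
Choosing $s/r$ to be a large constant gives $N_{Q^R}(r)\le CN_Q(r)$.

By (3.3) and (3.5), every limit point $\mathsf P_dQ$ of $Q^R$ satisfies the stated bounds. The limit point is unique, because nonzero elements of $E_d$ have $N(R)\ge cR^{-b'}$. Linearity and measurability follow. ∎

### 3.4 The pure lattice

Here $\mathbf t=0$. Call a magnetic insertion **negligible** if $N_O(R)=O(R^{-b})$ for all $b<x_2$. By Proposition 3.2(2), one exponent $b>x_1$ suffices.

Let $V$ be the space of symmetric magnetic insertions modulo negligible ones. Let $V'\subset V$ be defined by $N_O(R)=O(R^{-1})$. By Proposition 3.3, $\dim V=2$ and $\dim V'=1$. By (T1), $\sigma\notin V'$. For nonzero $O\in V$, put $x(O)=x_1$ if $O\in V'$ and $x(O)=x_0$ otherwise.

**Lemma 3.4.** *For nonzero $O\in V$, every blow-up limit of $O/N_O(R)$ as $R\to\infty$ is a nonzero field $u_j$ as in Proposition 3.1(3), with $x_j=x(O)$. Consequently*
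$$N_O(R)\asymp|A_R(O)|=R^{-x(O)+o(1)},\qquad A_{wR}(O)/A_R(O)\to w^{-x(O)}.$$

*Proof.* In Proposition 3.2(2), the second alternative holds just below $x(O)$ and the first holds just above it. Together with part 1, this gives
$$\limsup_{R\to\infty}N_O(sR)/N_O(R)\le Cs^{-x(O)}\max(s^\varepsilon,s^{-\varepsilon}).$$
Apply Lemma 2.3 and Proposition 3.1(3). ∎

Let $\tau_e$ denote translation by $e\in\mathbb T$.

**Lemma 3.5.** *For any magnetic $O$, the second difference $(\tau_e-1)(\tau_{e'}-1)O$ is negligible.*

*Proof.* Suppose $N_O(R)=O(R^{-a})$, and let $Q=(\tau_e-1)O$. We show that $N_Q(R)=O(R^{-b})$ for every free $b<a+1$. Two applications, starting from (3.2), prove the lemma.

If the bound fails, then $R^bN_Q(R)\to\infty$. By Proposition 3.2(1) and Lemma 2.3, $Q/N_Q(R)$ has a nonzero blow-up limit $u$. Choose $o$ with $u(o)\ne0$. By continuity, $\int_0^cu(o-se)\,ds\ne0$ for small $c>0$. So along the subsequence, the value of
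$$\sum_{0\le m<cR}\tau_{me}Q=\tau_{\lceil cR\rceil e}O-O$$
on a lattice approximation of $Ro$ has size at least $c'RN_Q(R)$. It is also $O(R^{-a})$. This contradicts $b<a+1$. ∎

For $z\in\mathbb C$, define $O(z)$ by barycentric interpolation between the translates of $O$ to the corners of the lattice triangle containing $z$. A finitely supported signed measure on $\mathbb T$ with zero mass and zero first moment is a combination of second differences. Hence *interpolating instead from a fixed sublattice changes $O(z)$ by a negligible insertion, uniformly in $z$*.

## 4 Proof of main theorems

### 4.1 Comparison of two meshes

Fix $b=x_2-3\varepsilon>2$. Fix $L$ so large that Section 3 applies to the finitely many exponents used below. From now on constants may depend on $L$.

Write $\mathbf 1$ for the ordinary law without a mark. For $0\le c\le1$, the insertion $\mathbf 1+c\sigma$ is a probability law: it places a mark with probability $c$. For a finite set $Y$, insert $Q$ at $0$ and $\mathbf 1+O$ at each point of $Y$. Let $\Phi_Y(Q,O)$ be the mass of the event that the mark of $Q$ is connected to some other mark.

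For each insertion point $y$, let $\rho_y$ be its distance to the nearest other one. Sums over $y$ run over all insertion points.

**Proposition 4.1.** *There is a linear map $\mathsf R:V\to V$ which acts by $\lambda^{x_1}$ on $V'$ and by $\lambda^{x_0}$ on $V/V'$, with the following properties. Fix representatives of the classes involved, and let all $\rho_y$ exceed a large constant $r_0$.*

1. *For $O_1,\dots,O_k\in V$,*
$$\Big\langle\prod_jO_j(z_j)\Big\rangle=\Big\langle\prod_j(\mathsf RO_j)(\zeta z_j)\Big\rangle+O\big(\rho(z)^{-kx_0-2+\varepsilon}\big).$$
2. *For $Q\in V$, $O\in\sigma+V'$ and small $c>0$, uniformly in $Y$,*
$$\big|\Phi_Y(Q,cO)-\Phi_{\zeta Y}(\mathsf RQ,c\mathsf RO)\big|\le C\exp\Big(C\sum_y\rho_y^{-1}\Big)\sum_y\rho_y^{-2+\varepsilon}.$$

*Proof.* In this proof, distances between cells are graph distances in $\Lambda$.

**Step 1: a flow of insertions.** Work under constant $\mathbf t=t$. For $O\in E_2$ and $j\ge3$ let
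$$Q_j(O)=\sum_{2^{j-1}<|x|\le2^j}\Xi_x\otimes O.$$
This is a symmetric magnetic insertion. By (2.1) and (3.2),
$$N_{Q_j(O)}(2^{j+1})\le C2^{2j}\,2^{-(4-\varepsilon)j}\,2^{-(x_0-\varepsilon)j}|O|=C2^{-(b+\varepsilon)j}|O|.$$
Hence $\mathsf G_tO=\sum_j\mathsf P_2Q_j(O)$ defines a bounded measurable family of linear maps of $E_2$. By (3.4), the remainder
$$W_J(O)=\sum_{j\le J}Q_j(O)-\mathsf G_tO=\sum_{j\le J}(Q_j-\mathsf P_2Q_j)-\sum_{j>J}\mathsf P_2Q_j$$
satisfies
$$N_{W_J(O)}(2^{J+1})\le C2^{-bJ}|O|.\tag{4.1}$$

Given $O\in V$, let $\zeta O$ be its copy on the flower lattice. Solve
$$\dot O_t=-\mathsf G_tO_t,\qquad O_{t=1}=\mathsf P_2(\zeta O),$$
and define $\mathsf RO$ as the class of $O_{t=0}$. This is a linear bijection of $V$.

**Step 2: truncation.** To differentiate in finitely many variables, let $\mathbf t^R$ equal $t$ on $D_R$ and $0$ outside. Consider a cell $x\in D_R$ at distance $d$ from the complement. The exponent $4-\varepsilon$ in (3.2) applies to $\Xi_x$ below radius $d$, and the exponent $6/5$ applies afterwards. There are $O(R)$ cells for each $d$. Thus under $\mathbf t^R$,
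$$\sum_{x\in D_R}N_{\Xi_x}(R/100)\le CR\sum_{d\ge1}d^{-4+\varepsilon}(d/R)^{6/5}\le CR^{-1/5}.\tag{4.2}$$

**Step 3: the eigenvalues.** Differentiate $\ell_R(O_t)$ under $\mathbf t^R$. Choose $J$ with $R/20<2^J\le R/10$. The term $\dot O_t$ and the cells with $|x|\le2^J$ combine into $W_J(O_t)$. The other cells are controlled by (2.1) and (4.2). So
$$\Big|\frac d{dt}\ell_R(O_t)\Big|\le CR^{-b}|O_t|+CR^{-1/5}N_{O_t}(R/100)\le o(1)\,|\ell_R(O_t)|,$$
where the last step is (3.3) with exponent $2<b$. By Gronwall's lemma, uniformly in $t$,
$$\ell_R^{\mathbf t^R}(O_t)=\ell_R(\mathsf RO)+o(|\ell_R(\mathsf RO)|).\tag{4.3}$$

At $t=1$ the truncated environments form a regular sequence. By Lemma 2.2(1), removing the truncation changes the left side by $o(N_O(R))$. Lemma 3.4 now gives, for $O\ne0$,
$$A_{2R}(\mathsf RO)\sim A_{2R/\lambda}(O)\sim\lambda^{x(O)}A_{2R}(O).$$
By the same lemma, $\mathsf RO-\lambda^{x(O)}O$ is zero if $O\in V'$, and lies in $V'$ otherwise. This identifies the eigenvalues.

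**Step 4: positivity.** Let $O\in\sigma+V'$. Use $\mathsf P_1$ with exponent $1$, and write $\mathsf P_1\sigma=c_tO^1$. By (3.3) with exponent $1/2$, we have $A_R(O^1)\ge cR^{-1/2}$. Hence $c_t=\lim_RA_R(\sigma)/A_R(O^1)$, which is at least the probability that $D_4$ is red. It follows that
$$O_t=a_t\sigma+O_t',\qquad|a_t|\le C,\qquad N_{O_t'}(r)\le C/r.$$
By (4.3) and (T1), $A_{2R}(O_t)\ge R^{-1/2}$ under $\mathbf t^R$ for large $R$. This forces $a_t>0$. For small $c$, therefore, $\mathbf 1+ca_t\sigma$ is a probability law, and
$$N_{\mathbf 1+cO_t}(r)\le1+C/r.\tag{4.4}$$

**Step 5: correlations along the flow.** Take insertion points in $\Lambda$. At each $y$ place $\iota_y\mathbf 1+O_{y,t}$, where $\iota_y\in\{0,1\}$ and $O_{y,t}$ follows the flow. When $\iota_y=1$, take $O_{y,t}=cO_t$ as in Step 4. By (3.2) and (4.4), the value of $N$ for this factor at radius $\rho_y/100$ is at most
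$$\mathcal N_y=C\rho_y^{-x_0+\varepsilon}\quad(\iota_y=0),\qquad\mathcal N_y=1+C/\rho_y\quad(\iota_y=1).$$

Choose $J_y$ with $\rho_y/20<2^{J_y}\le\rho_y/10$. Differentiate the mass of the relevant connection event under $\mathbf t^R$, with $R$ very large. There are two kinds of terms.

In the first kind, the factor at one point $y$ is replaced by
$$W_{J_y}(O_{y,t})+\iota_y\sum_{|x-y|\le2^{J_y}}\Xi_x.$$
By (4.1) and (3.2), this has $N(2^{J_y+1})\le C\rho_y^{-2+\varepsilon}\mathcal N_y$.

In the second kind, an additional $\Xi_x$ is inserted, with $|x-y|>\rho_y/20$ for all $y$. Let $d_x$ be the distance from $x$ to the insertion points. The disk $D_{d_x/2}(x)$ avoids all the disks $D_{\rho_y/100}(y)$. When it lies in $D_R$, it contributes a factor $Cd_x^{-4+\varepsilon}$ to (2.1). These factors sum to at most $C\sum_y\rho_y^{-2+\varepsilon}$. The remaining cells contribute $O(R^{-1/5})$ by (4.2).

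Integrate in $t$ and let $R\to\infty$, which is justified by RSW. The values at $t=0$ and $t=1$ differ by at most
$$C\sum_y\rho_y^{-2+\varepsilon}\prod_y\mathcal N_y.\tag{4.5}$$

For general points, first interpolate from the sublattice $\zeta^{-1}\Lambda$. Multiply by $\zeta$, replace each $\zeta O$ by $\mathsf P_2(\zeta O)$, and apply (4.5). Finally return to the chosen representatives and to interpolation from $\mathbb T$. Each replacement is by an insertion with $N(r)=O(r^{-b})$. Making them one factor at a time again costs at most (4.5). This proves both estimates. ∎

### 4.2 Proof of the expansion (1.1)

Let $S'$ span $V'$. Choose $\beta$ so that $S=\sigma-\beta S'$ is the other eigenvector of $\mathsf R$. Put
$$U(z)=\Big\langle\prod_jS(z_j)\Big\rangle,\qquad U_i(z)=\Big\langle S'(z_i)\prod_{j\ne i}S(z_j)\Big\rangle,$$
and write $e(z)=\rho(z)^{-kx_0-2+\varepsilon}$. By (2.1) and Lemma 3.4, terms with two or more factors $S'$ are $O(e)$. Hence
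$$\Big\langle\prod_j\sigma(z_j)\Big\rangle=U+\beta\sum_iU_i+O(e).$$

Proposition 4.1(1) gives
$$U(z)=\lambda^{kx_0}U(\zeta z)+O(e(z)),\qquad U_i(z)=\lambda^{kx_0+3/2}U_i(\zeta z)+O(e(z)).$$
Under iteration the errors form convergent geometric series. So the limits
$$F_k(z)=\lim_m\lambda^{mkx_0}U(\zeta^mz),\qquad H_{k,i}(z)=\lim_m\lambda^{m(kx_0+3/2)}U_i(\zeta^mz)$$
exist locally uniformly. They are continuous, and they differ from $U$ and $U_i$ by $O(e)$. This proves (1.1) with $G_k=\beta\sum_iH_{k,i}$, where so far homogeneity is known only for $w=\zeta$.

Repeat the argument with another permitted value $\zeta'$. The function $F_k(\zeta'z)-|\zeta'|^{-kx_0}F_k(z)$ scales under $\zeta$ with degree $-kx_0$. Comparing the two expansions shows that it is $O(\rho^{-kx_0-3/2})$, so it vanishes. The same reasoning shows that $F_k$ does not depend on the choices made. It then applies in turn to $G_k$.

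The four values of $\zeta$ generate a dense subgroup of $\mathbb C^*$. Indeed, this subgroup contains $7$, $19$ and the irrational rotation $\zeta_1/\bar\zeta_1$. Homogeneity follows by continuity. Finally $F_k>0$ by (T1). In particular $\pi(n)\asymp n^{-x_0}$. ∎

### 4.3 Proof of Theorem 1.1

Place an independent Poisson number of marks, with mean $h$, at each site. Then $M(h)$ is the probability that $0$ is connected to a mark. Put $R=h^{-48/91-\varepsilon}$.

**Step 1: distant marks.** Tile the plane by squares of side $m=h^{-48/91-\varepsilon/2}$. Call a square *poor* if the configuration restricted to the concentric square of side $3m$ has a cluster of diameter at least $m$ with fewer than $h^{-1-\varepsilon/2}$ sites. These events have finite-range dependence. Their probability tends to zero by (T1) and (T3).

By a Peierls argument, outside an event of probability $\exp(-ch^{-\varepsilon/2})$, every path from $0$ to distance $R/100$ visits a square that is not poor. A cluster that travels this far thus has at least $h^{-1-\varepsilon/2}$ sites in $B_{R/20}$. So deleting marks outside $B_{R/20}$ changes $M(h)$ by less than any power of $h$. The same holds for fixed multiples of $h$.

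**Step 2: a recurrence.** Let $\theta=\lambda^{-91/48}$, and fix a small $c>0$. Let $Y$ be a Poisson process in $B_R$, with intensity $\theta^2h/c$ per hexagon. For $j=0,1,2$ set
$$Y_j=\zeta^{-j}Y,\qquad c_j=c\lambda^{-jx_0}.$$
Retain each point of $Y_j$ with probability $c_j$, and move it to a corner of its triangle with barycentric probabilities. Away from the boundary, this gives Poisson marks of mean $\theta^{2-j}h$.

Let $\mathcal E$ be the event that:

- $|Y|\le h^{-1/10}$;
- all $\rho_y\ge\lambda^2r_0$;
- at most three points of $Y\cup\{0\}$ have $\rho_y\le h^{-1/10}$.

The first condition fails with superpolynomially small probability, and the second with probability $O(h^2R^2)$. Failure of the third produces two disjoint pairs at distance at most $2h^{-1/10}$. This has probability $O((h^{9/5}R^2)^2)=O(h)$. Thus $\mathbb P[\mathcal E^c]=O(h^{86/91-\varepsilon})$.

On $\mathcal E$ we have $\sum_y\rho_y^{-1}\le C$. The Poisson nearest-neighbor law gives
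$$\mathbb E\sum_y\rho_y^{-2+\varepsilon}\le ChR^2\cdot h^{1-\varepsilon/2}=O(h^{86/91-\varepsilon}).\tag{4.6}$$

We have $\mathsf R^j\sigma=\lambda^{jx_0}(\sigma+\gamma_jS')$ with $\gamma_j=\beta(\lambda^{3j/2}-1)$. Define
$$\Psi(\gamma)=\mathbb E\big[\Phi_Y\big(\sigma+\gamma S',\,c(\sigma+\gamma S')\big);\ \mathcal E\big].$$
The quantity $\Phi_{Y_j}(\sigma,c_j\sigma)$ is a conditional probability, so restricting to $\mathcal E$ costs at most $\mathbb P[\mathcal E^c]$. Applying Proposition 4.1(2) $j$ times and using (4.6), we obtain
$$M(\theta^{2-j}h)=\lambda^{jx_0}\Psi(\gamma_j)+O(h^{86/91-\varepsilon}).$$

Each term of $\Psi''$ contains two factors $S'$, and $N_{S'}(r)\le Cr^{-3/2}$. On $\mathcal E$, the Cauchy–Schwarz inequality gives $(\sum_y\rho_y^{-3/2})^2\le C\sum_y\rho_y^{-2}$. By (2.1) and (4.6), $\Psi$ is affine on bounded intervals up to $O(h^{86/91-\varepsilon})$. Up to this error, $M(\theta^{2-j}h)$ is therefore a linear combination of $\lambda^{jx_0}$ and $\lambda^{jx_1}$. With $p=5/91$, $q=77/91$ and $r=86/91-\varepsilon$, this says
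$$M(\theta^2h)-(\theta^p+\theta^q)M(\theta h)+\theta^{p+q}M(h)=O(h^r).\tag{4.7}$$

**Step 3: solving the recurrence.** The function $M_1(h)=M(\theta h)-\theta^qM(h)$ satisfies $M_1(\theta h)=\theta^pM_1(h)+O(h^r)$. Summing a geometric series gives $M_1(h)=A_1(h)h^p+O(h^r)$, where $A_1$ is continuous and $A_1(\theta h)=A_1(h)$. Do the same with $p$ and $q$ exchanged, and subtract:
$$M(h)=A(h)h^p+\tilde B(h)h^q+O(h^r).$$
Here $A$ and $\tilde B$ are continuous and invariant under $h\mapsto\theta h$.

Such an expansion holds for both $\lambda=\sqrt7$ and $\lambda=\sqrt{19}$. Let $\theta'$ be the other period. Then $A(\theta'h)-A(h)$ tends to zero as $h\to0$ and is $\theta$-periodic, so it vanishes. Since $\log\theta'/\log\theta$ is irrational, $A$ is constant. The same argument then applies to $\tilde B$.

Finally, Step 1 shows that $M(h)\ge\pi(R)/2\ge h^{5/91+\varepsilon}$ for small $h$. Hence $A>0$. ∎

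### 4.4 Proof of Theorem 1.3 and of $G_2=0$

**Lemma 4.2.** *Some $H_{k,1}$ is not identically zero, and $N_{S'}(n)=O(n^{-x_1})$.*

*Proof.* Insert $S'/N_{S'}(n)$ at $0$. Let $X$ be $n^{-91/48}$ times the number of sites of $B_{2n}\setminus B_n$ connected to the mark. Let $\mathsf m_n$ be the signed law of $X$, restricted to $(0,\infty)$.

By (2.1) and Lemma 3.4, $\mathsf m_n$ has bounded total variation, and its total mass is bounded away from zero. By (T4), its exponential moments are bounded.

No mass escapes to $0$. Indeed, with high probability every cluster crossing from $B_{n/2}$ to $\partial B_n$ continues a small macroscopic distance further, by RSW as in Step 4 of Appendix A. Then (T3) applies.

So every sequence has a subsequence along which $\mathsf m_n$ converges, with all its moments, to some $\mathsf m$ of nonzero mass. Some moment of order $m\ge1$ of $\mathsf m$ is nonzero. Otherwise $\int(1-e^{-aX})\,d\mathsf m=0$ for all $a$, and $a\to\infty$ gives a contradiction.

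This moment is the limit of
$$\frac{n^{-91m/48}}{N_{S'}(n)}\sum_{z_1,\dots,z_m}\big\langle S'(0)\sigma(z_1)\cdots\sigma(z_m)\big\rangle.$$
Tuples with two points within distance $\eta n$ contribute a quantity tending to zero with $\eta$, by (T4) and the two-point bound. For the other tuples, the summand is
$$H_{m+1,1}(0,z)+O(n^{-x_2-mx_0+\varepsilon}).$$
Since $N_{S'}(n)=n^{-x_1+o(1)}$, a nonzero limit forces $H_{m+1,1}\not\equiv0$. It also forces $n^{x_1}N_{S'}(n)$ to be bounded along the subsequence. The initial sequence was arbitrary. ∎

*Proof of Theorem 1.3.* Take $k$ from the lemma. Replace $\sigma(z_1)$ by $O^j(z_1)$, where $O^j=a_jS+b_jS'$ in $V$. This is the conditioning in the theorem. Section 4.2 applies, and the second term is
$$b_jH_{k,1}+a_j\beta\sum_{i\ge2}H_{k,i}.$$
Since $O^1,O^2$ form a basis of $V$, this cannot vanish for both $j$. ∎

*Proof that $G_2=0$.* Take inner states around $0$ and $1$. Let $q(i,i')$ be the limiting probability that their marked blocks are connected. It exists by the proof of Proposition 2.1. It is Möbius invariant because the full-plane scaling limit is [GMQ].

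Along a subsequence,
$$\frac{\langle S'(0)S(n)\rangle}{N_{S'}(n)N_S(n)}\longrightarrow q(\mu,\mu'),$$
where $\mu$ and $\mu'$ represent the fields $u_1$ and $u_0$ of Lemma 3.4. By (2.1) and Lemma 2.2(2), this number depends only on the two fields.

Apply a Möbius map fixing $0$ and $1$, with multipliers $2$ and $1/2$ there. The number is unchanged. By the covariance of $u_1$ and $u_0$, it is also multiplied by $2^{x_1-x_0}$. So it is zero.

Since $N_{S'}(n)N_S(n)=O(n^{-x_1-x_0})$, we get $G_2(0,n)=o(n^{-x_1-x_0})$. The expansion is unique, so $G_2$ is translation invariant as well as homogeneous. Hence $G_2=0$. ∎

## 5 Proof of the Liouville theorem

We first show that $\mathcal S_b$ is finite-dimensional. Conformal maps then act on it by matrices. This reduces the problem to conformally covariant fields, which satisfy differential equations.

### 5.1 Finite dimension

Approximate the measures $\mu_s$ of a field on the pure lattice. Lemma 2.2(2) gives
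$$\|u\|_r\le\sup\{|u(o)|:B_{r/3}\subset\Omega\subset B_{2r}\}.\tag{5.1}$$
The same holds for $u=p(\mu,\cdot)$ whenever $\mu$ is carried by inner states in $B_{r/20}$.

If $\|u\|_1\le1$, these approximations satisfy $\limsup N_n(4)\le1$. Apply Lemma 2.2 again with $s=4$. It shows that on domains containing $\bar B_{12}$, the field $u$ is represented by a measure from a fixed bounded tight family. For a weakly convergent sequence in this family, $p(\mu,\cdot)$ converges uniformly on each $\mathcal O_k(40)$. By Lemma 2.2(2) applied to differences, the sequence is Cauchy for $\|\cdot\|_{40}$.

Let $X$ be the Banach space obtained from the seminorm $\|\cdot\|_1$. We have shown that $\mathsf Su=u(40\,\cdot)$ is a compact operator on $X$. Write $X=X'\oplus X''$, where $X'$ is finite-dimensional, $\mathsf S$ is invertible on $X'$, and $\mathsf S$ has spectral radius below $40^{-b}$ on $X''$.

For $u\in\mathcal S_b$, the dilates $u^{(m)}=u(40^{-m}\,\cdot)$ satisfy
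$$u^{(m)}=\mathsf S^nu^{(m+n)},\qquad\|u^{(m)}\|_1=O(40^{bm}).$$
Letting $n\to\infty$ shows that they all lie in $X'$. So they are all determined by $u^{(0)}$, and $\dim\mathcal S_b\le\dim X'$.

### 5.2 Reduction to primary fields

For a conformal germ $\psi$ fixing $0$, put $(\psi u)(o)=p(\psi_*\mu_s,o)$ with $s$ small. By conformal invariance and (5.1), this does not depend on small $s$. For the same reasons it defines a field in $\mathcal S_b$.

We obtain a linear action of the group of germs. It is continuous under uniform convergence near $0$, and $(\psi u)(\psi o)=u(o)$ whenever $\psi$ is conformal on $\Omega$.

The action preserves neutrality, the magnetic property and color symmetry. This is clear on small domains. It extends to all domains because $w\mapsto u(wo)$ is real-analytic, by finite dimension.

Decompose $\mathcal S_b$ under $\mathbb C^*$ into generalized eigenspaces with **weights** $(x,s)$, corresponding to
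$$u(wo)=|w|^{-x}(w/|w|)^su(o),\qquad s\in\mathbb Z.$$
For $n\ge1$ and $c\in\mathbb C$, the time-one flow of $cz^{n+1}\partial_z$ acts as $\exp(cL_n+\bar c\bar L_n)$ for some matrices $L_n,\bar L_n$. Conjugating by $\mathbb C^*$ shows that these lower $x$ by $n$ and change $s$ by $\pm n$.

Call $v$ **primary** if all these matrices annihilate it. Applying them repeatedly to an eigenvector of weight $(x,s)$ produces a nonzero primary eigenvector of some weight $(x',s')$ with
$$x-x'\in\{0,1,2,\dots\},\qquad|s-s'|\le x-x',\qquad s-s'\equiv x-x'\pmod2.\tag{5.2}$$

Every germ tangent to the identity is a uniform limit near $0$ of compositions of the flows above. To see this, view $\psi(wz)/w$, $0\le w\le1$, as a time-dependent flow and use the Trotter formula. So a primary field is fixed by all such germs. By the Riemann mapping theorem, a primary eigenvector is then determined by its values
$$g_N(\theta)=v(\mathbb D;e^{i\theta_1},\dots,e^{i\theta_N}),\qquad\theta_1\le\dots\le\theta_N\le\theta_1+2\pi.$$
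Here $N$ is even, the first arc is red, and $g_0$ refers to a monochromatic boundary. Adding $\alpha$ to all angles multiplies $g_N$ by $e^{is\alpha}$.

### 5.3 Equations and boundary conditions

Explore the interface from $e^{i\theta_j}$ for a short time. By the domain Markov property, convergence to radial $\mathrm{SLE}_6$, and Proposition 2.1, the value of any field on the remaining state is a local martingale. For a primary eigenvector this gives
$$\mathcal L_jg_N:=3\partial_j^2g_N+\sum_{l\ne j}\cot\frac{\theta_l-\theta_j}2\,\partial_lg_N=-xg_N.\tag{5.3}$$
The equation holds first in the sense of distributions. The average $\mathcal L=N^{-1}\sum_j\mathcal L_j$ is elliptic, so $g_N$ is smooth in the interior. For generalized eigenvectors, $x$ is replaced by the generator of dilations.

Let one arc have small length $\delta$, with the other endpoints fixed. Let $\Gamma$ be the map on outcomes which forgets this arc if it is red, and merges the blocks of its neighbors if it is blue. Then
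$$\Gamma_*g_N=g_{N-2}+O(\delta^{2/3}).\tag{5.4}$$
Indeed, $\Gamma$ has the same effect as recoloring the small arc, unless both a red and a blue arm run from that arc to macroscopic distance. Each arm has probability $O(\delta^{1/3})$ by Cardy's formula. They are negatively correlated by the Harris inequality.

At $\delta=0$, RSW shows that $g_N$ itself is the image of $g_{N-2}$ under a map of outcomes.

**The case $g_{N-2}=0$, $N\ge4$.** Then $g_N$ vanishes whenever two angles coincide. Put
$$h=\prod_{j<l}\sin^{1/3}\frac{\theta_l-\theta_j}2.$$
The operator $\mathcal L=\frac3Nh^{-2}\nabla\cdot h^2\nabla$ is symmetric for $h^2d\theta$. From $\Delta h^3=-\frac{N(N^2-1)}{12}h^3$ we get
$$h^{-1}\mathcal Lh=-\frac{N^2-1}{12}+\frac1N\Big(3\Delta+2\sum_{j<l}\cot\frac{\theta_j-\theta_l}2\,(\partial_j-\partial_l)\Big).$$
This is the Calogero–Sutherland operator, whose link with radial SLE was observed by Cardy [Car].

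It is triangular on the symmetrizations of $e^{im\cdot\theta}$, where $m_1\ge\dots\ge m_N$, $m_j-m_l\in\mathbb Z$ and $\sum m_j=s$. It therefore has a complete system of trigonometric polynomial eigenfunctions $P_m$, the Jack polynomials. The eigenvalues $-x$ are given by
$$x=\frac{N^2-1}{12}+\frac1N\Big(3\sum_jm_j^2+2\sum_{j<l}(m_j-m_l)\Big).\tag{5.5}$$

The functions $hP_m$ and the components of $g_N$ are bounded and vanish on the boundary. By optional stopping, they are eigenfunctions of the self-adjoint semigroup of the killed $\mathcal L$-diffusion. Hence each component of $g_N$ is a combination of those $hP_m$ which satisfy (5.5).

If $m$ is not constant, the second term of (5.5) is at least $\frac{N-1}N(2+\frac3N)$. This gives $x\ge53/16$ for $N=4$ and $x\ge5$ for $N=6$. Below these values,
$$g_N=h\,e^{is(\theta_1+\dots+\theta_N)/N}\,\mathbf v$$
for a constant vector $\mathbf v$. As $h\asymp\delta^{1/3}$, condition (5.4) then forces
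$$\Gamma_*\mathbf v=0\quad\text{for every arc.}\tag{5.6}$$

### 5.4 Neutral fields

Let $v$ be a nonzero neutral primary eigenvector. For $N=0,2$ there is only one outcome, so $g_0=g_2=0$. Let $N\ge4$ be minimal with $g_N\ne0$. By (5.5), $x\ge5/4$. With (5.2), this proves the first claim of Proposition 3.1(1).

Now suppose that $v$ is color symmetric and $x<4$. By (5.5), $N\le6$.

If $N=6$, outcomes are partitions of three red arcs. Forgetting arc $3$ in (5.6) gives $\mathbf v_{123}+\mathbf v_{12|3}=0$, and similarly for the other two arcs. Merging arcs $1$ and $2$ gives $\mathbf v_{123}+\mathbf v_{13|2}+\mathbf v_{23|1}=0$. Since the total mass is zero, these equations imply $\mathbf v=0$. So $N\ne6$.

If $N=4$, let $g$ be the mass of a red crossing. Color symmetry and zero total mass give
$$g(\theta_2,\theta_3,\theta_4,\theta_1+2\pi)=-g(\theta).$$
Thus $m_j\in\frac12+\mathbb Z$. By (5.5), the only possibilities with $x<4$ are $m=(\frac12,\frac12,\frac12,\pm\frac12)$ and their reflections. Their weights are $(2,\pm2)$ and $(\frac72,\pm1)$.

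By (5.2), every weight of a color symmetric neutral field with $\operatorname{Re}x<4$ therefore has $1\le|s|\le3$. Invariance under rotation by $\pi/3$ requires $s\in6\mathbb Z$. This completes Proposition 3.1(1).

### 5.5 Magnetic fields

Here the masses of the unmarked outcomes are determined by those of the marked ones. Let $v$ be a nonzero magnetic primary eigenvector with $\operatorname{Re}x<x_2$.

First, $g_2\ne0$. Otherwise $g_0=0$ too. By (5.5), the minimal $N$ with $g_N\ne0$ is then $4$, and (5.6) applies. Let $a$ be the entry of $\mathbf v$ for "the two red arcs are joined and marked". Let $a_j$ be the entry for "they are separate and arc $j$ is marked". Then (5.6) reads
$$a+a_1=0,\qquad a+a_2=0,\qquad a+a_1+a_2=0.$$
So $\mathbf v=0$, a contradiction. This cancellation removes the four-arm exponent $5/4$, which would have produced $\Omega=55/91$.

It follows that $v\mapsto g_2$ is injective on each generalized eigenspace of magnetic primaries with $\operatorname{Re}x<x_2$. Indeed, its kernel is dilation invariant by (5.3), so a nonzero kernel would contain an eigenvector.

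Write the marked entry of $g_2$ as $e^{is(\theta_1+\theta_2)/2}f(\theta)$, with $\theta=\theta_2-\theta_1$. By continuity and (5.4),
$$f(0)=0,\qquad f(2\pi-\delta)=f(2\pi)+O(\delta^{2/3}).\tag{5.7}$$

If $s\ne0$, the equation $\mathcal L_1g_2=\mathcal L_2g_2$ becomes $6f'=\cot(\theta/2)f$. Then $f=c\sin^{1/3}(\theta/2)$, and (5.7) gives $c=0$. Hence $s=0$, and
$$\mathcal Lf=3f''+\cot(\theta/2)f'=3w^{-1}(wf')',\qquad w=\sin^{2/3}(\theta/2).$$

Since $\mathcal Lf$ is bounded, $wf'$ has finite limits at both endpoints. By (5.7) the limit at $2\pi$ is zero. So $\mathcal L$ is symmetric on such functions, and there are no Jordan blocks.

Substitute $y=\sin^2(\theta/4)$. The functions $y^{1/6}J_m(y)$, with $J_m$ a suitable Jacobi polynomial of degree $m\ge0$, form a complete system of eigenfunctions satisfying (5.7). They do not vanish at $y=1$. Their eigenvalues are simple and are given by
$$x=\tfrac34\big(m+\tfrac16\big)\big(m+\tfrac56\big)=\tfrac5{48},\ \tfrac{77}{48},\ \tfrac{221}{48},\ \dots$$
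The first is the one found in [LSW].

Thus the only primary weights below $x_2$ are $(x_0,0)$ and $(x_1,0)$. Each has multiplicity at most one, and a nonzero field of either weight is nonzero on the red disk.

By (5.2), the only other possible weights below $x_2$ are $(x_0+1,\pm1)$. These do not occur in a symmetric field. Finally, every vector of weight $(x_0,0)$ or $(x_1,0)$ is primary, since there is no weight to which it could be lowered. This proves Proposition 3.1(2) and (3). ∎

## Appendix A Proof of Proposition 2.1

**Step 1: an energy bound.** The orthogonality below is from [O, Section 2]. We repeat the short argument because our graphs need not be simple.

Take a polygon made of tiles, with three boundary points $v_1,v_2,v_3$ in counterclockwise order. Join them to an extra vertex $v_*$ outside. Together with the tile boundaries, this forms a trivalent plane graph $\mathcal G$. Let $\tau=e^{2\pi i/3}$.

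Sample a uniform even subgraph of $\mathcal G$. For a point $m$ on an edge, define a vector $H(m)$ indexed by pairs consisting of a circuit $\gamma$ of the subgraph and a component of $\mathcal G\setminus\gamma$. Its entry is $1$ if that component contains $m$, and $0$ otherwise.

Then $\mathbb E\langle H(m),H(m')\rangle$ is the expected number of circuits in a uniform subgraph with odd degree exactly at $m$ and $m'$. To see this, fix $\gamma$ and toggle a path from $m$ to $m'$ in $\mathcal G\setminus\gamma$.

At a vertex $v$, take nearby points $m_1,m_2,m_3$ on its edges in counterclockwise order, and put $Z_v=\sum_j\tau^jH(m_j)$. Only a circuit through $v$ contributes, so $|Z_v|\le1$. We claim that
$$\mathbb E\langle Z_v,Z_{v'}\rangle=0\qquad(v\ne v').$$
Sample a subgraph which is odd at $v$ and $v'$, and move the two defects to $m_j$ and $m'_k$. Unless three paths join $v$ to $v'$, the number of circuits is a function of $j$ plus a function of $k$. If three paths join them, it is a constant plus $\mathbf 1\{j+k\equiv c\bmod3\}$. In both cases its sum against $\tau^{j-k}$ vanishes.

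The observable of Khristoforov and Smirnov [KhS] is
$$F(m)=\sum_j\tau^j\,\mathbb P[m\text{ is linked to }v_j],$$
for a uniform subgraph of the polygon which is odd at $m,v_1,v_2,v_3$. All three edges at $v_*$ are used with probability $1/4$, and counting circuits as above gives $F(m)=4\,\mathbb E\langle H(m),Z_{v_*}\rangle$. Orthogonality and Bessel's inequality now yield, around every interior vertex $v$,
$$F(m_j)=F_v+a_v\tau^j,\qquad\sum_v|a_v|^2\le C.\tag{A.1}$$
On each boundary arc, $F$ moves monotonically along a side of the triangle $(1,\tau,\tau^2)$. Its position on that side is a crossing probability [KhS].

**Step 2: RSW and Cardy's formula.** Consider a regular sequence of mesh $\delta$, and a smooth $g$ with compact support in the domain. The centers of the three tiles at $v$ form a triangle. Let $d_j$ be its counterclockwise side vectors and $g_j$ the values of $g$ at their midpoints. Each side occurs twice with opposite signs, so
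$$\sum_v\sum_jg_jF(m_j)d_j=0.$$

Substitute (A.1). The terms in $F_v$ sum to $2i\int F\,\bar\partial g+o(1)$. If the three tiles are of one kind, then $\sum_j\tau^jd_j=0$, and the term in $a_v$ is $O(\delta^2|a_v|)$. At the other $o(\delta^{-2})$ vertices it is $O(\delta|a_v|)$. Both sums tend to zero by the Cauchy–Schwarz inequality. So every weak limit of $F$ is holomorphic.

In a rectangle, (A.1) bounds an interpolation of $F$ in $H^1$. Hence boundary traces converge in $L^2$ along a subsequence, and the limit maps each boundary arc into the corresponding side of the triangle.

The limit is then the conformal map onto the triangle. Indeed, transport it to the triangle and subtract the identity. The difference is parallel to each side along that side, so it extends by reflection to a bounded entire function. It is therefore constant, and so zero.

Monotonicity on the boundary now gives Cardy's formula in rectangles. In particular, no sequence with $L_n\to\infty$ can have crossing probabilities of $3\times1$ rectangles tending to zero. This proves uniform RSW for some $L_0$.

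In general domains, RSW supplies equicontinuity and the boundary values of $F$ as in [S, KhS, BCL1]. With the holomorphicity just proved, Cardy's formula follows for Carathéodory convergent domains along every regular sequence.

**Step 3: the full scaling limit.** Given the environment, the model is an independent fair coloring of a trivalent tiling. RSW and Cardy's formula therefore imply convergence of the exploration paths to $\mathrm{SLE}_6$ [KeS].

The computation in [SW] then bounds the six-arm and half-plane three-arm probabilities in annuli of fixed large ratio. By the compactness argument used for RSW, and by independence of disjoint annuli, these probabilities decay with exponents above $2$ and $1$ respectively. This holds uniformly in the environment, after increasing $L_0$.

These are the inputs from which Camia and Newman [CN1, CN2] construct the full scaling limit. So every regular sequence has the same conformally invariant limit as the pure lattice. In particular, connection events between boundary arcs of a smooth annulus converge jointly to the same limit; see also [GPS, Section 2].

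**Step 4: rough boundaries.** Let $(i_n,o_n)\to(i,o)$. Use coordinates given by conformal maps of $\Omega_n\setminus K_n$ onto round annuli, chosen to converge locally uniformly. In these coordinates, RSW makes a monochromatic crossing of a boundary half-annulus of large ratio unlikely [KeS, Proposition 2.6].

Let $U_s$ be the smooth subannulus at distance $s$ from the boundary, defined by the limiting map and marked at the same angles. Fix $\delta>0$. We claim that, with probability tending to $1$ as $n\to\infty$ and then $s\to0$, the following holds. Every monochromatic path in $U_s$ from $\partial U_s$ to distance $10\delta$ is joined in its own color to the true boundary, within distance $20\delta$ of its starting point.

To prove the claim, cut $\partial U_s$ into intervals of length $\delta$. For one interval and one color, reveal successively the leftmost disjoint crossings from the interval to distance $\delta$. Their number is tight, and every such crossing meets one of them. Once one of them is revealed, the region to its right is unexplored. It fails to be joined to the true boundary only if a path of the other color runs in that region from distance $O(s)$ to distance of order $\delta$ from its foot. This has probability tending to zero, which proves the claim.

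For small $\delta$, with high probability no arm runs from distance $30\delta$ to distance $\sqrt\delta$ from a marked point. On these events, red connections in $U_s$ extend to the corresponding true arcs, and so do the blue paths that separate red arcs. The two outcomes are then equal.

Letting $n\to\infty$, $s\to0$ and $\delta\to0$ proves convergence and conformal invariance. Continuity of $p$ follows because the convergence holds along all approximating sequences. ∎

## References

- [AA] A. Aharony, J. Asikainen. Fractal dimensions and corrections to scaling for critical Potts clusters. *Fractals* 11 (2003).
- [AL] M. Avellaneda, F.-H. Lin. Compactness methods in the theory of homogenization. *Comm. Pure Appl. Math.* 40 (1987).
- [B1] V. Beffara. Is critical 2D percolation universal? *In and Out of Equilibrium 2* (2008).
- [B2] V. Beffara. Conformal invariance for percolation on mesoscopic triangulations, as described in [O, Section 1.2].
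- [BCL1] I. Binder, L. Chayes, H. K. Lei. On convergence to SLE$_6$ II. *J. Stat. Phys.* 141 (2010).
- [BCL2] I. Binder, L. Chayes, H. K. Lei. On the rate of convergence for critical crossing probabilities. *Ann. Inst. H. Poincaré Probab. Statist.* 51 (2015).
- [BR] I. Binder, L. Richards. Convergence rates of random discrete model curves approaching SLE curves in the scaling limit. Preprint (2020).
- [Cam] F. Camia. Conformal covariance of connection probabilities and fields in 2D critical percolation. *Comm. Pure Appl. Math.* 77 (2024).
- [Car] J. Cardy. Stochastic Loewner evolution and Dyson's circular ensembles. *J. Phys. A* 36 (2003).
- [CCK] F. Camia, R. Conijn, D. Kiss. Conformal measure ensembles for percolation and the FK-Ising model. *Sojourns in Probability Theory and Statistical Physics II* (2019).
- [CN1] F. Camia, C. M. Newman. Two-dimensional critical percolation: the full scaling limit. *Comm. Math. Phys.* 268 (2006).
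- [CN2] F. Camia, C. M. Newman. Critical percolation exploration path and SLE$_6$: a proof of convergence. *Probab. Theory Related Fields* 139 (2007).
- [DGLZ] H. Du, Y. Gao, X. Li, Z. Zhuang. Sharp asymptotics for arm probabilities in critical planar percolation. arXiv:2205.15901.
- [GMQ] E. Gwynne, J. Miller, W. Qian. Conformal invariance of CLE$_\kappa$ on the Riemann sphere for $\kappa\in(4,8)$. *Int. Math. Res. Not.* (2021).
- [GPS] C. Garban, G. Pete, O. Schramm. Pivotal, cluster, and interface measures for critical planar percolation. *J. Amer. Math. Soc.* 26 (2013).
- [KeS] A. Kemppainen, S. Smirnov. Random curves, scaling limits and Loewner evolutions. *Ann. Probab.* 45 (2017).
- [KhS] M. Khristoforov, S. Smirnov. Percolation and $O(1)$ loop model. Preprint (2021).
- [Ki] D. Kiss. Large deviation bounds for the volume of the largest cluster in 2D critical percolation. *Electron. Commun. Probab.* 19 (2014).
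- [LSW] G. Lawler, O. Schramm, W. Werner. One-arm exponent for critical 2D percolation. *Electron. J. Probab.* 7 (2002).
- [MNW] D. Mendelson, A. Nachmias, S. Watson. Rate of convergence for Cardy's formula. *Comm. Math. Phys.* 329 (2014).
- [N] B. Nienhuis. Analytical calculation of two leading exponents of the dilute Potts model. *J. Phys. A* 15 (1982).
- [O] OpenAI. Cardy's formula for critical Poisson–Voronoi percolation. Preprint, github.com/openai/math (2026).
- [S] S. Smirnov. Critical percolation in the plane. *C. R. Acad. Sci. Paris* 333 (2001).
- [Sch] O. Schramm. Conformally invariant scaling limits: an overview and a collection of problems. *Proc. ICM* (2006).
- [SW] S. Smirnov, W. Werner. Critical exponents for two-dimensional percolation. *Math. Res. Lett.* 8 (2001).
- [SXZ] X. Sun, S. Xu, Z. Zhuang. Annulus crossing formulae for critical planar percolation. Preprint (2024).
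- [Z] R. M. Ziff. Correction-to-scaling exponent for two-dimensional percolation. *Phys. Rev. E* 83 (2011).
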